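\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\IH}{\mathbb H}
\newcommand{\IL}{\mathbb L}
\newcommand{\IR}{\mathbb R}
\newcommand{\IS}{\mathbb S}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\e}{\epsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the extension problem for quasiconformal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the extension problem for a uniformly quasiconformal group of the sphere $S^n$, $n\geq 5$, in the case where the group is torsion free and convex cocompact: the action extends to an action on hyperbolic space by uniformly bi-Lipschitz homeomorphisms. The dilatation and the topology of the limit set are arbitrary. For torsion free convex cocompact convergence groups with non-empty ordinary set we prove existence and uniqueness of a topological extension for all $n\geq 4$.
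\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every quasiconformal homeomorphism of the sphere $S^n$ extends to a quasiconformal homeomorphism of the ball $B^{n+1}$. In arbitrary dimension this is a theorem of Tukia and V\"ais\"al\"a \cite{TV82}. Their extension does not respect composition, and so it leaves open the corresponding question for groups. A group of homeomorphisms is called \emph{quasiconformal} if all its elements are $K$-quasiconformal for one $K$.

\begin{problem}[The extension problem]\label{problem}
Let $\Gamma$ be a discrete quasiconformal group of $S^n$. Does the action extend to an action of $\Gamma$ on $B^{n+1}$ as a quasiconformal group?
\end{problem}

Discrete quasiconformal groups are convergence groups in the sense of Gehring and Martin \cite{GM}, and there is a topological version of the problem in which one asks to extend a convergence group of the sphere to a convergence group of the ball. For background see \cite{GM,Kapovich,Martin-survey}.

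In dimensions one and two the answer to Problem~\ref{problem} is positive, because the group is quasiconformally conjugate to a M\"obius group. This is due to Markovic \cite{Markovic} for $n=1$ and to Sullivan \cite{Sullivan81} and Tukia \cite{Tukia80} for $n=2$. For $n\geq3$ such a conjugacy need not exist \cite{Tukia81,Martin86,FS}, and the extension has to be constructed by other means.

We call a convergence group \emph{convex cocompact} if it is an infinite word hyperbolic group and its limit set is equivariantly homeomorphic to its Gromov boundary. For a non-elementary group this says that all limit points are conical \cite{Bowditch,Tukia98}. For M\"obius groups it is the usual notion. Our main result answers Problem~\ref{problem} for the torsion free groups in this class.

\begin{theorem}\label{main}
Let $n\geq5$ and let $\Gamma$ be a torsion free convex cocompact quasiconformal group of $S^n$. Then the action extends to an action on the closed ball $B^{n+1}$ in which, for some $L$, every element is $L$-bi-Lipschitz for the hyperbolic metric of the interior. In particular the extended group is quasiconformal.
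\end{theorem}

Reflecting the extension in $S^n$ gives a quasiconformal group of $S^{n+1}$ with the same limit set, so the theorem can be iterated.

\begin{corollary}
Let $\Gamma$ be a subgroup, not necessarily finitely generated, of a group as in Theorem~\ref{main}. Then $\Gamma$ extends to a quasiconformal group of $S^{n+k}$ for every $k\geq1$.
\end{corollary}

In the topological version we gain one dimension, and the extension is unique.

\begin{theorem}\label{top}
Let $n\geq4$ and let $\Gamma$ be a torsion free convex cocompact convergence group of $S^n$ whose limit set is not all of $S^n$. Then $\Gamma$ extends to a convergence group of $B^{n+1}$. Any two such extensions are conjugate by a homeomorphism of $B^{n+1}$ which is the identity on $S^n$.
\end{theorem}

Here is how these results relate to earlier work. If the limit set is the whole sphere, Theorem~\ref{main} follows from Tukia's conjugacy theorem \cite{Tukia86}, and the counterpart of Theorem~\ref{top} is due to Bartels, L\"uck and Weinberger \cite{BLW} for $n\geq5$. Freedman \cite{Freedman} treated the topological problem for free groups with Cantor limit set as a problem in surgery theory. Lafont and Tshishiku \cite{LT} constructed aspherical manifolds with boundary for hyperbolic groups whose boundary is a Sierpinski space, and Poincar\'e pairs attached to groups acting on manifolds appear in the work of Kapovich and Kleiner \cite{KK}. The proof of Theorem~\ref{top} follows this line of ideas. Tukia \cite{Tukia85} studied the related problem of extending a map which is compatible with given M\"obius groups.

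The proof of Theorem~\ref{main} has three steps. Let $\Omega\subset S^n$ be the ordinary set.
\begin{enumerate}
\item[(I)] Show that $\Omega/\Gamma$ bounds a compact aspherical manifold $W$ with fundamental group $\Gamma$. This uses the Farrell--Jones Conjecture for hyperbolic groups \cite{BLR,BL}.
\item[(II)] Attach an exponentially growing collar to $W$ and pass to the universal covering $N$. Compare $N$ with $\IH^{n+1}$ at a large scale.
\item[(III)] Improve this comparison to a bi-Lipschitz homeomorphism.
\end{enumerate}
Step (III) is where the quasiconformal problem differs most from the topological one. A homeomorphism at bounded distance from a given quasi-isometry carries no bound on the dilatation. One needs the same Lipschitz constant everywhere, and there is as yet no group action on $\IH^{n+1}$ which could provide it. Our Recognition Theorem~\ref{recognition} obtains the constant by working in boxes adapted to the geodesics asymptotic to one point at infinity. Measuring control separately along and across these geodesics is an idea of Farrell and Jones \cite{FJ}. The reduction of infinitely many local problems to finitely many is modelled on \cite{TV82}. For negatively curved $N$ a theorem of this kind was proven by Xie \cite{Xie}; our $N$ is only a Lipschitz manifold and has no curvature. Compare also the surgery theory of bounded geometry in \cite{Attie,BW}.

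We do not settle Problem~\ref{problem} for all discrete groups. Convex cocompactness is needed to make $W$ compact, and the absence of torsion is needed for the vanishing of the surgery obstruction. For $n=4$ we lack a Lipschitz structure on $\Omega/\Gamma$. For $n=3$ Step (I) is a four-dimensional surgery problem, compare \cite{Freedman} and the recent preprint \cite{PD4}.

\section{Preliminaries}

\subsection{Conventions and notation}

Throughout $m=n+1$. Manifolds are topological and have no boundary unless one is mentioned.

\subsubsection{Convergence groups}
A group $\Gamma$ of homeomorphisms of a compact metrizable space is a \emph{convergence group} if every sequence of distinct elements has a subsequence which, for some points $a$ and $b$, converges to $a$ locally uniformly away from $b$. The points $a$ and $b$ that occur form the limit set $\Lambda$. The action on its complement $\Omega$ is properly discontinuous.

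For a convex cocompact group we identify $\Lambda$ with $\partial\Gamma$. We will repeatedly use the following fact.
\begin{enumerate}
\item[(C)] If $\gamma_i\to\xi\in\partial\Gamma$ in $\Gamma\cup\partial\Gamma$, then $\gamma_i\to\xi$ locally uniformly on $\Omega$.
\end{enumerate}
Indeed, on $\partial\Gamma$ a subsequence converges to $\xi$ away from one point, so $a=\xi$ whenever $\partial\Gamma$ has at least three points. If it has two points, we choose the identification such that (C) holds.

\subsubsection{Coarse notions}
A map $u$ between metric spaces is a \emph{coarse embedding} if for every $r$ there is $r'$ such that $d(p,q)\leq r$ implies $d(u(p),u(q))\leq r'$, and $d(u(p),u(q))\leq r$ implies $d(p,q)\leq r'$. A space is \emph{uniformly contractible} if for every $r$ there is $r'$ such that every ball of radius $r$ contracts in the concentric ball of radius $r'$.

\subsubsection{Controlled equivalences and sections}
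We use the maximum norm on $\IR^m$. For $D\subset\IR^m$ we write $D^\rho$ for the open $\rho$-neighborhood. Let $N$ be an $m$-manifold and $f\colon N\to\IR^m$ a proper map. It is a \emph{$\delta$-equivalence over} an open set $U$ if there are a map $g\colon U\to N$ and homotopies from $fg$ and from $gf|_{f^{-1}(U)}$ to the inclusions whose tracks have diameter less than $\delta$. The tracks of the second homotopy are measured after applying $f$. A \emph{$\delta$-section} of $f$ on an open set $O\subset\IR^m$ is an embedding $s\colon O\to N$ with $|fs(y)-y|<\delta$ for all $y\in O$.

\subsection{Approximation theorems}

The following is the local and relative form of the $\alpha$-approximation theorem of Chapman and Ferry \cite{CF}. It is what their handle induction gives when it is applied to finitely many small handles which meet $C$ and miss $A$.

\begin{theorem}[Chapman--Ferry]\label{CF}
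Let $m\geq5$. Let $A\subset C$ be compact and $A'\subset U$ open subsets of $\IR^m$ with $A\subset A'$ and $C\subset U$. For every $\e>0$ there is $\delta>0$ with the following property. Suppose that a proper map $f\colon N\to\IR^m$ from any $m$-manifold is a $\delta$-equivalence over $U$ and a homeomorphism over $A'$. Then $f$ is $\e$-close to a map which is a homeomorphism over a neighborhood of $C$ and agrees with $f$ on $f^{-1}(A)$.
\end{theorem}

We write LIP for locally bi-Lipschitz, with no uniform constant. We need three results of Sullivan \cite{Sullivan79}. Detailed proofs, including the quantitative statement (iii), are in \cite[Sections~3 and~4]{TV81}.

\begin{theorem}[Sullivan]\label{sullivan}
Let $k\neq4$.
\begin{enumerate}
\item[(i)] Every $k$-manifold has a LIP structure. A LIP structure given near a closed subset can be kept near that subset.
\item[(ii)] An open embedding between LIP $k$-manifolds which is LIP near a closed set can be approximated by LIP embeddings which agree with it on that set. A homeomorphism between quasiconformal $k$-manifolds can be approximated by locally quasiconformal homeomorphisms.
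\item[(iii)] Let $A\subset\IR^k$ be compact, $A_+$ a compact neighborhood of $A$, $\e>0$ and $L\geq1$. There are $\eta>0$ and $L^*$ with the following property. Every locally $L$-bi-Lipschitz embedding $h\colon\operatorname{int}A_+\to\IR^k$ with $|h-\id|<\eta$ agrees on $A$ with an $L^*$-bi-Lipschitz homeomorphism of $\IR^k$ which is supported in $A_+$ and $\e$-close to the identity.
\end{enumerate}
\end{theorem}

\subsection{Manifolds with finitely many local models}

A \emph{LIP length manifold} is a proper length space which is locally bi-Lipschitz homeomorphic to Euclidean space.

\begin{definition}\label{models}
A LIP length $m$-manifold $N$ has \emph{finitely many local models} if there is $L_0$ such that the following holds for every $R$. There is a finite set of pointed LIP length $m$-manifolds $(V,v)$ such that each ball $B(p,R)\subset N$ has an $L_0$-bi-Lipschitz open embedding $\iota$ into one of them with $d(\iota(p),v)\leq1$.
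\end{definition}

Note that the image of $\iota$ then contains $B(\iota(p),R/L_0)$, since a path starting at $\iota(p)$ of length less than $R/L_0$ cannot leave it.

\section{Outline of the proof}\label{outline}

Let $\Gamma$ be as in Theorem~\ref{main}. If $\Omega=\emptyset$, then $\Gamma$ is quasiconformally conjugate to a M\"obius group \cite{Tukia86}. By \cite{TV82} the conjugating map extends to a bi-Lipschitz homeomorphism of $\IH^m$, and we are done. From now on $\Omega\neq\emptyset$.

Using \cite{TV82}, choose for each $\gamma\in\Gamma$ a bi-Lipschitz extension $\hat\gamma$ to $\IH^m$, with a constant independent of $\gamma$. These maps need not form a group. We will prove the following statements.
\begin{enumerate}
\item[(i)] The quotient $Y=\Omega/\Gamma$ is the boundary of a compact aspherical manifold $W$ with fundamental group $\Gamma$ (Proposition~\ref{filling}).
\item[(ii)] From $W$ one obtains a uniformly contractible LIP length $m$-manifold $N$ with finitely many local models and an isometric $\Gamma$-action. There is a coarse embedding $u\colon N\to\IH^m$ such that $d(u(\gamma p),\hat\gamma u(p))$ is bounded independently of $\gamma$ and $p$ (Proposition~\ref{comparison}).
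\item[(iii)] There is a bi-Lipschitz homeomorphism $s\colon\IH^m\to N$ such that $us$ is at bounded distance from the identity (Theorem~\ref{recognition}).
\end{enumerate}
Then $\gamma\mapsto s^{-1}\gamma s$ is an action on $\IH^m$ by uniformly bi-Lipschitz homeomorphisms. Since $s^{-1}$ is at bounded distance from $u$, the map $s^{-1}\gamma s$ is at bounded distance from $\hat\gamma$. It therefore extends continuously to the closed ball with boundary values $\gamma$. This proves Theorem~\ref{main}. Theorem~\ref{top} is deduced from (i) in Section~\ref{section-compactify}.

We begin by checking that $Y$ is a closed manifold. Since the action on $\Omega$ is free and proper, only compactness is in question.

\begin{lemma}\label{cocompact}
A convex cocompact convergence group of $S^n$ acts cocompactly on $\Omega$.
\end{lemma}

\begin{proof}
Let $(\cdot|\cdot)$ be the Gromov product at $1$ on $\Gamma\cup\partial\Gamma$. Choose $\kappa>0$ such that
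\[
(a|c)\geq\min\{(a|b),(b|c)\}-\kappa,
\]
and such that $(g|\xi)\geq|g|-\kappa$ and $(g^{-1}|g^{-1}\xi)\leq\kappa$ whenever $g$ lies on a geodesic ray from $1$ to $\xi$. Fix an integer $R>10\kappa$.

If the lemma is false, then for every $\e>0$ some orbit $\Gamma x_0\subset\Omega$ stays within spherical distance $\e$ of $\Lambda$. Given $x_k$, choose $\xi_k\in\Lambda$ within $\e$ of $x_k$, let $g_k$ be the point at distance $R$ on a ray from $1$ to $\xi_k$, and put $x_{k+1}=g_k^{-1}x_k$. The finitely many elements of length $R$ are uniformly continuous on $S^n$. For small $\e$ we therefore have $(\xi_{k+1}|g_k^{-1}\xi_k)\geq R$, and hence $(g_k^{-1}|g_{k+1})\leq2\kappa$.

Put $\gamma_k=g_0\cdots g_{k-1}$. From $(\gamma_{k+1}^{-1}|g_k^{-1})=R-(\gamma_k^{-1}|g_k)$ we get by induction that $(\gamma_k^{-1}|g_k)\leq3\kappa$. Thus $|\gamma_k|\to\infty$ and $(\gamma_k^{-1}|\xi_k)\leq4\kappa$. Along a subsequence $\gamma_k^{-1}\to\zeta\in\partial\Gamma$, and by (C) also $x_k=\gamma_k^{-1}x_0\to\zeta$. So $\xi_k$ is eventually within $2\e$ of $\zeta$, which for small $\e$ gives $(\xi_k|\zeta)\geq R$. Then eventually $(\gamma_k^{-1}|\xi_k)\geq R-\kappa$, a contradiction.
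\end{proof}

\section{Filling in the quotient}

In this section and the next, $\Gamma$ is a torsion free convex cocompact convergence group of $S^n$ with $n\geq4$ and $\Omega\neq\emptyset$. Let $w\colon\Gamma\to\{\pm1\}$ be the orientation character of the action on $S^n$.

\subsection{A Poincar\'e pair}

Let $\tilde P$ be a contractible Rips complex for $\Gamma$ such that $\overline P=\tilde P\cup\partial\Gamma$ is a compact absolute retract and $\partial\Gamma$ is a $Z$-set in it \cite{BM}. Choose an equivariant map $q\colon\Omega\to\tilde P$. Let $X$ be the mapping cylinder of $Y\to\tilde P/\Gamma$. It is a model for $B\Gamma$, and the preimage of $Y$ in its universal covering $\tilde X$ is $\Omega$.

\begin{lemma}\label{continuous}
The map $q$ extends by the identity of $\Lambda$ to a continuous map $\bar q\colon S^n\to\overline P$.
\end{lemma}

\begin{proof}
Let $y_i\in\Omega$ converge to $\xi\in\Lambda$. By Lemma~\ref{cocompact} we can write $y_i=\gamma_ix_i$ with the $x_i$ in a compact subset of $\Omega$. The $\gamma_i$ leave every finite set, and by (C) their only accumulation point is $\xi$. Hence $q(y_i)=\gamma_iq(x_i)\to\xi$.
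\end{proof}

\begin{lemma}\label{PD}
The pair $(X,Y)$ is an $m$-dimensional Poincar\'e pair with orientation character $w$.
\end{lemma}

\begin{proof}
The mapping cylinder $E$ of $\bar q$ is compact and contractible. Its closed subset $\Sigma=S^n\times\{0\}\cup\Lambda\times[0,1]$ deformation retracts onto $S^n$, and $E-\Sigma=\tilde X-\Omega$. Therefore
\[
H^j(X,Y;\IZ\Gamma)\cong H^j_c(\tilde X-\Omega)\cong\check H^j(E,\Sigma)\cong\tilde H^{j-1}(S^n).
\]
This group is $\IZ$, with $\Gamma$ acting by $w$, for $j=m$, and it is zero otherwise.

The chain complex of $(\tilde X,\Omega)$ is equivalent to a finite free $\IZ\Gamma$-complex. By the computation above its $w$-twisted $m$-dual $D_*$ is equivalent to a projective resolution of $\IZ$. So evaluation identifies $H_m(X,Y;\IZ^w)$ with $\operatorname{Hom}_\Gamma(H_0(D_*),\IZ)\cong\IZ$. Let $[X]$ be a generator. The cap product $-\cap[X]\colon D_*\to C_*(\tilde X)$ is an isomorphism on $H_0$. Neither complex has other homology, so it is a chain equivalence.

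Under our identification the coboundary $H^n_c(\Omega)\to H^m_c(\tilde X-\Omega)$ is the map $H^n_c(\Omega)\to H^n(S^n)$ given by extension by zero. It sends each local orientation class to a generator. Hence $\partial[X]$ is a fundamental class of $Y$.
\end{proof}

\subsection{Surgery}

For a torsion free hyperbolic group the groups $\operatorname{Wh}(\Gamma)$, $\tilde K_0(\IZ\Gamma)$ and $K_i(\IZ\Gamma)$, $i<0$, vanish \cite{BLR}. Moreover the assembly map
\begin{equation}\label{assembly}
H_j(B\Gamma;\IL^w)\to L_j(\IZ\Gamma,w)
\end{equation}
is bijective for all $j$; see \cite{BL}, and \cite{BL-twisted} for the orientation character. Here $\IL$ is the periodic quadratic $L$-theory spectrum of $\IZ$. The way in which these results produce manifolds with a prescribed boundary is well known, compare \cite{LT} and the discussion in \cite[Section~13]{DH}.

\begin{proposition}\label{filling}
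There is a compact $m$-manifold $W$ with $\partial W=Y$ and a homotopy equivalence $W\to X$ which is the identity on $Y$. Any two such manifolds are homeomorphic relative to $Y$, compatibly up to homotopy relative to $Y$ with their maps to $X$.
\end{proposition}

\begin{proof}
We use Ranicki's algebraic surgery exact sequence \cite{Ranicki},
\[
H_j(X;\IL\langle1\rangle^w)\to L_j(\IZ\Gamma,w)\to\IS_j(X)\to H_{j-1}(X;\IL\langle1\rangle^w)\to L_{j-1}(\IZ\Gamma,w),
\]
where $\IL\langle1\rangle$ is the $1$-connective cover of $\IL$. For a finite Poincar\'e pair of dimension $m\geq5$ with manifold boundary, the total surgery obstruction relative to the boundary lies in $\IS_m(X)$ and vanishes if and only if $W$ exists. In that case the structure set relative to the boundary is $\IS_{m+1}(X)$. See \cite[Sections~17, 18 and Appendix~A]{Ranicki}. Decorations play no role because of the vanishing results above.

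By Lemma~\ref{PD} and since $Y\neq\emptyset$, we have $H_j(X;A)\cong H^{m-j}(X,Y;A^w)=0$ for all $j\geq m$ and all coefficient modules $A$. The cofiber of $\IL\langle1\rangle\to\IL$ has homotopy only in degrees $\leq0$. The Atiyah--Hirzebruch spectral sequence shows that its $w$-twisted homology on $X$ vanishes in degrees $\geq m$. Together with \eqref{assembly} this implies that $H_j(X;\IL\langle1\rangle^w)\to L_j(\IZ\Gamma,w)$ is bijective for $j\geq m$ and injective for $j=m-1$. Thus $\IS_m(X)=\IS_{m+1}(X)=0$.
\end{proof}

In particular the universal covering $\tilde W$ is a contractible $\Gamma$-manifold whose boundary is the $\Gamma$-space $\Omega$.

\section{Compactifying the universal covering}\label{section-compactify}

\begin{proof}[Proof of Theorem~\ref{top}]
Choose a length metric on $W$. Then $\tilde W$ is a proper Gromov hyperbolic space, and $\Gamma$ acts on its compactification $\overline W=\tilde W\cup\partial\Gamma$ as a convergence group. The space $\overline W$ is an absolute retract and $\partial\Gamma$ is a $Z$-set in it, since these properties pass from $\tilde P$ to any other contractible finite dimensional ANR with a free, proper and cocompact action; see \cite[Lemma~1.4]{Bestvina} and \cite{GuM}. The argument of Lemma~\ref{continuous} shows that the subspace $\Omega\cup\partial\Gamma\subset\overline W$ is the given $\Gamma$-space $S^n$.

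This sphere is a $Z$-set in $\overline W$. To see it, let $H_t$ instantly push $\overline W$ off $\partial\Gamma$, and let $G_t$ be the lift to $\tilde W$ of a homotopy which pushes $W$ off its boundary along a collar. The tracks of $G_t$ are bounded, so $G_t$ extends by the identity on $\partial\Gamma$. For $t>0$ the image of $G_tH_t$ misses $S^n$.

Ancel and Guilbault \cite{AG} proved that the union of two $Z$-compactifications of open $m$-manifolds, $m\geq5$, along a common $Z$-boundary is a closed manifold. So the double of $\overline W$ along $S^n$ is a closed manifold. The sphere $S^n$ is locally $1$-co-connected in it, being a $Z$-set on either side, and is therefore locally flat \cite{Daverman}. Thus $\overline W$ is a compact contractible manifold with boundary $S^n$. By the Poincar\'e Conjecture and the Schoenflies theorem it is a ball. Composing with a cone, we may take the homeomorphism $\overline W\to B^m$ to be the identity on $S^n$. This gives the extension.

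Now consider any extension of $\Gamma$ to a convergence group of $B^m$. Its limit set is again $\Lambda$, because the limit of a collapsing sequence can be read off on $S^n$. Hence $W'=(B^m-\Lambda)/\Gamma$ is an aspherical manifold with boundary $Y$, and it is homotopy equivalent to $X$ relative to $Y$. Since $H_m(W',Y;\IZ^w)\neq0$, it is compact. Proposition~\ref{filling} yields an equivariant homeomorphism $B^m-\Lambda\to\tilde W$ which is the identity on $\Omega$. By the argument of Lemma~\ref{continuous}, now applied to the ball, it extends by the identity of $\Lambda$ to a continuous bijection $B^m\to\overline W$. This is the required conjugacy.
\end{proof}

\section{A Lipschitz recognition theorem for hyperbolic space}

This section involves no group action on $N$. Its aim is the following result.

\begin{theorem}[Recognition Theorem]\label{recognition}
Let $m\geq5$, let $N$ be a uniformly contractible LIP length $m$-manifold with finitely many local models, and let $u\colon N\to\IH^m$ be a coarse embedding. Then there is a bi-Lipschitz homeomorphism $s\colon\IH^m\to N$ such that $us$ is at bounded distance from the identity.
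\end{theorem}

\subsection{Geometric preparations}

We write $\IH^m=\IR^n\times\IR$ with the metric $e^{2t}dx^2+dt^2$. The maps $(x,t)\mapsto(e^{-c}x+b,t+c)$ form a transitive group $G$ of isometries which are affine in these coordinates. A \emph{chart of shape} $(S,T)$ is the composition of an element of $G$ with the map
\[
\IH^m\to\IR^m,\qquad(x,t)\mapsto(x/S,t/T).
\]
Composing a chart with a translation in the $\IR^n$-direction gives a chart of the same shape.

\begin{lemma}\label{bounded-equivalence}
After a bounded change, $u$ is a Lipschitz quasi-isometry and there is a map $v\colon\IH^m\to N$ such that $uv$ and $vu$ are homotopic to the identities by homotopies with uniformly bounded tracks.
\end{lemma}

\begin{proof}
Choose a maximal $1$-separated set $\{p_a\}\subset N$. The functions $\max\{0,2-d(\cdot,p_a)\}$ have sum at least $1$, and by Definition~\ref{models} a bounded number of them are non-zero at any point. Normalize them to a partition of unity and use it to average the points $u(p_a)$ in the coordinates $(x,t)$. Averaging commutes with $G$. Hence the result is Lipschitz and at bounded distance from $u$. We call it $u$ again.

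Triangulate $\IH^m$ with mesh at most $1$, and let $Z$ be the union of the closed simplices which meet $u(N)$. Send each vertex of $Z$ to a point of $N$ whose image is within distance $1$ of it, and extend over the skeleta using uniform contractibility. This gives $v\colon Z\to N$ with $uv$ at bounded distance from the inclusion. Then $vu$ is at bounded distance from the identity. Dominating $N$ by a finite dimensional complex of small mesh and inducting over skeleta once more, we find a homotopy $vu\simeq\id$ with bounded tracks. It is proper, so $H^m_c(N)\cong\IZ$ is a summand of $H^m_c(Z)$. A proper closed subset of $\IH^m$ has trivial $H^m_c$. Therefore $Z=\IH^m$, and $u$ is a coarse equivalence between length spaces, hence a quasi-isometry. For $uv$ use the geodesic homotopy.
\end{proof}

We fix such a map $u$, and $r$ such that all tracks, measured in $\IH^m$, have diameter at most $r$. A point within distance $r$ of $(x,t)$ differs from it by at most $r$ in the last coordinate and by at most $re^{r-t}$ in the others. We obtain the following estimate.

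\begin{lemma}\label{gain}
If $2r/T<\delta$ and $2re^{r+2T}/S<\delta$, then $\psi u$ is a $\delta$-equivalence over $\IR^n\times(-2,2)$ for every chart $\psi$ of shape $(S,T)$.\qed
\end{lemma}

\subsection{Extending a section}

In this subsection $A\subset C\subset\IR^m$ are compact and $A'$, $U$ are bounded open sets with $A\subset A'$ and $C\cup\overline{A'}\subset U$. The sets $A$ and $A'$ may be empty.

\begin{lemma}\label{one-section}
For $\e>0$ there is $\delta>0$, depending only on $\e$ and the four sets, with the following property. If $f\colon N\to\IR^m$ is a $\delta$-equivalence over $U$ and $s$ is a LIP $\delta$-section on $A'$, then there is a LIP $\e$-section on a neighborhood of $C$ which agrees with $s$ on $A$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $A_0$ of $A$ and open sets $A_0\subset A_1\Subset A_2\Subset A_3\Subset A'$.

We claim that $f^{-1}(A_3)\subset s(A')$ for small $\delta$. Let $f(p)=y\in A_3$, and let $g$ be the controlled homotopy inverse. Join $p$ to $g(y)$ by a track, join $g(y)$ to $gfs(y)$ by the image of a segment, and join $gfs(y)$ to $s(y)$ by a track. The $f$-image of this path stays within $4\delta$ of $y$. Let $B\subset A'$ be the closed ball of radius $10\delta$ about $y$. The path misses $s(\partial B)$, which by invariance of domain is the frontier of $s(B)$. So $p\in s(B)$.

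Choose $\chi\colon\IR^m\to[0,1]$ with support in $A_3$ and equal to $1$ on $A_2$, and put
\[
f_1=f+(\chi\circ f)\cdot(s^{-1}-f).
\]
Then $|f_1-f|<\delta$. For small $\delta$ it follows that $f_1$ is a $10\delta$-equivalence over a fixed smaller neighborhood of $C\cup\overline{A'}$, that $f_1^{-1}(A_1)=s(A_1)$, and that $f_1=s^{-1}$ on this set. Apply Theorem~\ref{CF} to $f_1$ with the compact sets $A_0\subset A_0\cup C$ and accuracy $\e/3$. If also $\delta<\e/3$, the inverse of the resulting map is a $2\e/3$-section of $f$ near $A_0\cup C$ which agrees with $s$ on $A_0$. Make it LIP relative to $A$ by Theorem~\ref{sullivan}(ii).
\end{proof}

The next proposition adds a uniform Lipschitz bound. It is important that $\delta$ does not depend on $S$, $T$ or $L$.

\begin{proposition}\label{uniform}
For $0<\e<1$ there is $\delta>0$, depending only on $\e$ and the four sets, such that for all $S$, $T$, $L$ there is $L'$ with the following property. Let $\psi$ be a chart of shape $(S,T)$ such that $f=\psi u$ is a $\delta$-equivalence over $U$, and let $s$ be a locally $L$-bi-Lipschitz $\delta$-section of $f$ on $A'$. Then $f$ has a locally $L'$-bi-Lipschitz $\e$-section on a neighborhood of $C$ which agrees with $s$ on $A$.
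\end{proposition}

\begin{proof}
Choose a compact neighborhood $A_+\subset A'$ of $A$ and a compact neighborhood $C_+\subset U$ of $C\cup A_+$. Let $\delta<1$ be given by Lemma~\ref{one-section} for $A_+$, $C_+$, $A'$, $U$ and $\e/3$. Fix $S$, $T$, $L$, and let $(f_i,s_i)_{i\in I}$ be the family of all pairs satisfying the hypotheses.

Charts of one shape differ by isometries, and $u$ is a quasi-isometry. So there are $R_0$ and points $p_i$ with $f_i^{-1}(U^1)\subset B(p_i,R_0)$ for all $i$. Take $R>L_0(L_0R_0+2)$ and embeddings $\iota_i\colon B(p_i,R)\to V_i$ into models $(V_i,v_i)$ as in Definition~\ref{models}. The compact ball $K_i\subset V_i$ of radius $L_0R_0+1$ about $v_i$ contains $\iota_i(B(p_i,R_0))$ and lies in the image of $\iota_i$.

The maps $f_i\iota_i^{-1}|_{K_i}$ and $\iota_is_i|_{A_+}$ are uniformly bounded and equicontinuous. Let $\eta'>0$. By the Arzel\`a--Ascoli theorem we can divide $I$ into finitely many classes such that indices $i$, $k$ in one class have the same pointed model and satisfy
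\[
|f_i\iota_i^{-1}-f_k\iota_k^{-1}|<\e/3\ \text{ on }K_k,\qquad d(\iota_is_i,\iota_ks_k)<\eta'\ \text{ on }A_+.
\]
Select one index $k$ in each class. Lemma~\ref{one-section} gives a LIP $\e/3$-section $s_k'$ of $f_k$ near $C_+$ which agrees with $s_k$ on $A_+$. These finitely many maps have a common local bi-Lipschitz constant on $C_+$.

Let $i$ be in the class of $k$. For $y\in A_+$ the point $\iota_k^{-1}\iota_is_i(y)$ is joined to $s_k(y)$ by a path of length less than $L_0\eta'$. If $LL_0\eta'$ is less than the distance from $A_+$ to the complement of $A'$, this path lifts through $s_k$. Hence
\[
h=s_k^{-1}\iota_k^{-1}\iota_is_i
\]
is defined on $A_+$. It is a locally $L^2L_0^2$-bi-Lipschitz embedding with $|h-\id|<LL_0\eta'$. For sufficiently small $\eta'$, Theorem~\ref{sullivan}(iii) provides an $L^*$-bi-Lipschitz homeomorphism $\tilde h$ which is supported in $A_+$, is $\e/3$-close to the identity and equals $h$ on $A$. Here $L^*$ is independent of $i$. Define
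\[
s_i'=\iota_i^{-1}\iota_ks_k'\tilde h\colon\operatorname{int}C_+\to N.
\]
This embedding agrees with $s_i$ on $A$, and its local bi-Lipschitz constant is bounded independently of $i$. In the sequence $f_is_i'(y)$, $f_ks_k'(\tilde h(y))$, $\tilde h(y)$, $y$, consecutive terms differ by less than $\e/3$. So $s_i'$ is an $\e$-section.
\end{proof}

\subsection{Induction over a slab}

Let $D_0$ be either empty or $\IR^n\times\{1/2\leq|t|\leq1\}$.

\begin{proposition}\label{slab}
For $\e>0$ there is $\delta>0$ such that for all $S$, $T$, $L$ there is $L'$ with the following property. Let $\psi$ be a chart of shape $(S,T)$ such that $f=\psi u$ is a $\delta$-equivalence over $\IR^n\times(-2,2)$, and let $s_0$ be a locally $L$-bi-Lipschitz $\delta$-section on $D_0^{1/4}$. Then $f$ has a locally $L'$-bi-Lipschitz $\e$-section on a neighborhood of $\IR^n\times[-1,1]$ which agrees with $s_0$ on $D_0$.
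\end{proposition}

\begin{proof}
Color the boxes $Q=(z+[0,1]^n)\times[-1,1]$, $z\in\IZ^n$, with colors $1,\dots,2^n$ according to $z$ modulo $2$. Different boxes of one color are at distance at least $1$. Let $D_k$ be the union of $D_0$ and the boxes of color at most $k$, and put $\rho_k=2^{-k-2}$. For a box $Q$ of color $k$ consider
\[
A=\overline{D_{k-1}^{\rho_k}}\cap\overline{Q^{1/2}},\qquad
A'=D_{k-1}^{\rho_{k-1}}\cap Q^{3/4},\qquad
C=A\cup\overline{Q^{\rho_k}},\qquad U=Q^1.
\]
Up to translation in the $\IR^n$-direction these sets depend only on $k$. Put $\e_{2^n}=\min\{\e,1/8\}$. Going downwards, let $\e_{k-1}\leq\e_k$ be a value of $\delta$ which Proposition~\ref{uniform} provides for these sets and $\e_k$. Put $\delta=\e_0$.

We construct inductively an $\e_k$-section $s_k$ on $D_k^{\rho_k}$ whose local bi-Lipschitz constant is independent of $\psi$ and $s_0$. For each box $Q$ of color $k$ apply Proposition~\ref{uniform} to $s_{k-1}|_{A'}$. This gives an $\e_k$-section $s_Q$ near $C$, with a constant independent of $Q$. Let $s_k$ be $s_{k-1}$ on $D_{k-1}^{\rho_k}$ and $s_Q$ on $Q^{\rho_k}$. These definitions agree on the overlap, which lies in $A$.

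It remains to see that $s_k$ is injective. If $s_k(y)=s_k(y')$, then $|y-y'|<2\e_k\leq1/4$. So either both points lie in $D_{k-1}^{\rho_k}$, or both lie in the set $C$ of one box $Q$ and $s_k$ agrees with $s_Q$ at both. In each case $y=y'$.
\end{proof}

\subsection{Proof of the Recognition Theorem}

We treat the even slabs first and the odd slabs afterwards, with the same vertical scale and a larger horizontal scale.

Let $\delta_2$ be given by Proposition~\ref{slab} for $D_0\neq\emptyset$ and $\e=1/10$. Put $\e_1=\min\{\delta_2,1/10\}$, and let $\delta_1$ be given by the same proposition for $D_0=\emptyset$ and $\e_1$. Choose $T$ and then $S$ such that the inequalities of Lemma~\ref{gain} hold for $\min\{\delta_1,\delta_2\}$. Put $S_j=S$ for even $j$ and $S_j=e^TS$ for odd $j$, and consider the charts
\[
\psi_j(x,t)=(e^{jT}x/S_j,\;t/T-j),\qquad j\in\IZ.
\]
They have only two shapes.

For even $j$, Proposition~\ref{slab} gives an $\e_1$-section $\sigma_j$ of $\psi_ju$. Define
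\[
s_{\mathrm{ev}}=\sigma_j\psi_j\quad\text{on }\{|t/T-j|<9/10\},\quad j\text{ even}.
\]
On this region $us_{\mathrm{ev}}$ changes $t$ by less than $\e_1T$ and $x$ by less than $\e_1Se^{-jT}$. Since $\e_1\leq1/10$, different regions have disjoint images. So $s_{\mathrm{ev}}$ is an embedding, and it has a uniform local bi-Lipschitz constant.

For odd $j$ the map $s_{\mathrm{ev}}\psi_j^{-1}$ is defined on $\IR^n\times\{1/10<|t|<19/10\}$, which contains $D_0^{1/4}$. It is a $\delta_2$-section of $\psi_ju$. Indeed its vertical error is less than $\e_1$, and its horizontal error is less than
\[
\e_1Se^{-(j-1)T}\cdot e^{jT}/(e^TS)=\e_1.
\]
Proposition~\ref{slab} gives a $1/10$-section $\sigma_j$ near $\IR^n\times[-1,1]$ which agrees with it on $D_0$, again with a constant independent of $j$.

Define $s=\sigma_j\psi_j$ on $\{|t/T-j|\leq1/2\}$ for all $j\in\IZ$. For odd $j$ this formula remains valid on $\{|t/T-j|\leq1\}$. Hence $s$ is a well defined local homeomorphism with a uniform local bi-Lipschitz constant. Moreover $us$ is at bounded distance from the identity. In particular $s$ is proper, so it is a covering map, and it is a homeomorphism because $N$ is contractible. Both spaces are length spaces, so $s$ is bi-Lipschitz.\qed

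\section{From the compact filling to hyperbolic space}

We return to a quasiconformal group $\Gamma$ as in Section~\ref{outline}, and prove statement (ii) made there.

\subsection{Construction of $N$}

The charts coming from $\Omega\subset S^n$ make $Y$ a quasiconformal manifold. Since $n\neq4$, it has a LIP structure by Theorem~\ref{sullivan}(i). Pulling this structure back along a homeomorphism provided by Theorem~\ref{sullivan}(ii), we may assume that its charts are locally quasiconformal. Choose a compatible length metric $d$ on each component of $Y$, of diameter greater than $1$, and lift it to $\Omega$. Points in different components have infinite distance.

Let $W$ be as in Proposition~\ref{filling} and put $M=W\cup_Y Y\times[-1,\infty)$. By Theorem~\ref{sullivan}(i) there is a LIP structure on $M$ which is the product structure near $Y\times[0,\infty)$. Give $M$ a compatible length metric in which a Lipschitz path $(y,t)$ in $Y\times[0,\infty)$ has speed $(e^{2t}|\dot y|^2+\dot t^2)^{1/2}$. Let $N$ be the universal covering of $M$. It contains $\Omega\times[0,\infty)$, and $\Gamma$ acts cocompactly on the complement of $\Omega\times(t_0,\infty)$ for every $t_0$.

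\begin{lemma}
The manifold $N$ is uniformly contractible and has finitely many local models.
\end{lemma}

\begin{proof}
Take finitely many bi-Lipschitz charts $\varphi\colon B(0,2)\to Y$ such that the images of $B(0,1)$ cover $Y$. The lifts of $\varphi\times\id$ embed $B(0,2)\times(0,\infty)\subset\IH^m$ in $N$, with a common local bi-Lipschitz constant $L_0$. Given $R$, there is $t_0$ such that this domain contains the hyperbolic ball of radius $3L_0R$ about each point of $B(0,1)\times(t_0,\infty)$. So for $p\in\Omega\times(t_0,\infty)$ the ball $B(p,R)$ has an $L_0$-bi-Lipschitz embedding in the homogeneous space $\IH^m$, and it contracts in $B(p,L_0^2R)$.

The remaining points form a cocompact set. For them use the contractibility of $N$, and take as models $N$ itself with finitely many base points.
\end{proof}

\subsection{The comparison map}

Here we use the ball model of $\IH^m$, with origin $o$. For a triple $\theta$ of distinct points of $S^n$ let $z(\theta)\in\IH^m$ be the center of the ideal triangle which it spans. By the Morse lemma $d(z(\gamma\theta),\hat\gamma z(\theta))$ is bounded independently of $\gamma$ and $\theta$. The maps $\widehat{\gamma\gamma'}$ and $\hat\gamma\hat\gamma'$ are therefore at uniformly bounded distance.

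Call a triple $(y,y',y'')$ in $\Omega$ \emph{adapted} to $(y,t)\in\Omega\times[0,\infty)$ if its three $d$-distances lie in $[e^{-t}/2,e^{-t}]$. Such triples can be found on a geodesic starting at $y$, and the notion is $\Gamma$-invariant. Put
\[
u(y,t)=z(\theta)
\]
for some adapted triple $\theta$. The rest of $N$ is covered by the translates of a compact set $K_0$. For a point $p$ there, choose $\gamma$ with $p\in\gamma K_0$ and put $u(p)=\hat\gamma o$.

\begin{lemma}\label{cone}
Let $D\subset\Omega$ be compact. On $D\times[0,\infty)$ the map $u$ is a coarse embedding, it is independent of the choices up to bounded distance, and $u(y,t)$ is at bounded distance from the ray $[o,y)$.
\end{lemma}

\begin{proof}
Let $D'\subset\Omega$ be a compact neighborhood of the closed $1$-neighborhood of $D$, and put $d'=\min\{d,2\}$. Quasiconformal maps are locally quasisymmetric \cite{Vaisala}, and a locally quasisymmetric embedding of a compact space is quasisymmetric \cite{TV80}. So the identity of $D'$ is quasisymmetric from $d'$ to the spherical metric.

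Call two triples in a metric space \emph{$\lambda$-comparable} if the diameter of their union is at most $\lambda$ times each distance between two entries of the same triple. Quasisymmetric maps and their inverses preserve this relation, up to a controlled change of $\lambda$. In particular the three spherical distances in an adapted triple $\theta$ are all comparable to one number $\rho$. Hence $z(\theta)$ is at bounded distance from a point of $[o,y)$ whose Euclidean distance from $y$ is comparable to $\rho$. It follows that two such triples have centers at bounded distance if and only if they are $\lambda$-comparable in the spherical metric for bounded $\lambda$.

On the other hand, points $(y,t)$ and $(y',t')$ of $D\times[0,\infty)$ are at bounded distance in $N$ if and only if $|t-t'|$ and $e^td'(y,y')$ are bounded. This says that their adapted triples are $\lambda$-comparable for $d'$ with bounded $\lambda$. All three assertions follow.
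\end{proof}

\begin{proposition}\label{comparison}
The map $u\colon N\to\IH^m$ is a coarse embedding, and $d(u(\gamma p),\hat\gamma u(p))$ is bounded independently of $\gamma$ and $p$.
\end{proposition}

\begin{proof}
Choose a compact set $D$ with $\Gamma D=\Omega$. Two triples adapted to the same point are the translates, by one element of $\Gamma$, of two triples adapted to a point of $D\times[0,\infty)$. By Lemma~\ref{cone} their centers are at uniformly bounded distance. This gives the second assertion on $\Omega\times[0,\infty)$. On the rest of $N$ it holds because only finitely many translates of $K_0$ meet $K_0$.

Call a subset of $N$ \emph{basic} if it has the form $K\cup(E\times[0,\infty))$ with $K\subset N$ and $E\subset\Omega$ compact. By Lemma~\ref{cone} the map $u$ is a coarse embedding on each basic set. The translates of the basic set $F=K_0\cup(D\times[0,\infty))$ cover $N$. In view of the second assertion it suffices to compare $d(p,p')$ with $d(u(p),u(p'))$ for $p\in F$.

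The $r$-neighborhood of $F$ lies in a basic set. So a bound on $d(p,p')$ gives a bound on $d(u(p),u(p'))$.

For the converse it is enough to show that, given $r$, only finitely many $\gamma$ satisfy $d(u(\gamma F),u(F))\leq r$, since finitely many translates of $F$ lie in a basic set. Suppose that infinitely many $\gamma_i$ do. After passing to a subsequence they converge locally uniformly on $\Omega$ to a point $a\in\Lambda$. Then $\gamma_iD\to a$. Also $\hat\gamma_io\to a$, because $\hat\gamma_io$ is at bounded distance from $z(\gamma_i\theta)$ for a fixed triple $\theta$ in $\Omega$. By Lemma~\ref{cone} and the Morse lemma, $u(\gamma_iF)$ lies in a uniformly bounded neighborhood of the union of the rays from $\hat\gamma_io$ to $\gamma_iD$. So the $r$-neighborhoods of the sets $u(\gamma_iF)$ converge to $a$ in the closed ball. But the closure of $u(F)$ meets $S^n$ only in points of $D$, and $a\notin D$. This is a contradiction.
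\end{proof}

This establishes the last of the statements in Section~\ref{outline} and completes the proof of Theorem~\ref{main}.

\end{document}
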